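\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

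\begin{document}

\title[Singularities of general type]{A boundedness criterion for singularities of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14B05, Secondary 14E30, 14J17.}

\begin{abstract}
An isolated Gorenstein singularity which is not log canonical has positive volume, and its log canonical modification degenerates it to a cone. We prove that a class of such singularities of fixed dimension degenerates in this way to a bounded family if and only if its volumes form a finite set, if and only if its multiplicities and geometric genera are bounded. In particular, volumes of Gorenstein singularities accumulate only when the multiplicity tends to infinity, and the volumes of isolated complete intersection singularities of a given dimension form a discrete set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Singularities, like projective varieties, fall into three classes according to the sign of a canonical divisor. The klt singularities correspond to Fano varieties, the strictly log canonical ones to Calabi--Yau varieties, and the remaining ones to varieties of general type.
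For the first class the boundedness problem is well understood. Xu and Zhuang proved that klt singularities whose normalized volume is bounded from below degenerate to a bounded family of cones, and that normalized volumes are discrete away from zero~\cite{XZ24}, as had been conjectured (see~\cite{HLQ23}).
The third class has its own volume. It was introduced for surfaces by Wahl~\cite{Wah90}, and in all dimensions by Boucksom, de Fernex, and Favre~\cite{BdFF12} and by Fulger~\cite{Ful13}, who expected it to behave like the volume of a projective variety.
For surfaces one can work with resolution graphs. Ganter proved that the volumes of Gorenstein surface singularities satisfy the descending chain condition~\cite{Gan96}, and Chen and Ishii studied the singularities on which the related invariant $-K^2$ is fixed~\cite{CI98}.
In higher dimensions, Zhang proved that the positive volumes of Gorenstein singularities are bounded away from zero~\cite{Zha14}.
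This leaves the counterparts of the two results of Xu and Zhuang: which classes of non-log canonical singularities are bounded up to degeneration, and where do their volumes accumulate?
We do not know of a conjectural answer in the literature. In this article, we answer both questions for Gorenstein singularities of any dimension.

We say that a normal singularity $x\in X$ is \emph{of general type} if $K_X$ is $\qq$-Cartier, $X\setminus\{x\}$ is klt, and $X$ is not log canonical. This includes every isolated Gorenstein singularity of positive volume.
The log canonical modification of $X$ defines a filtration of its local ring. The spectrum $X_0$ of the associated graded ring is a flat degeneration of $X$, which we call the \emph{associated cone}.
As in the klt case, one has to pass to a degeneration in order to obtain bounded families.

\begin{introthm}\label{main}
Let $n\geq 2$ and let $\mathcal C$ be a class of $n$-dimensional Gorenstein singularities of general type. The following conditions on $\mathcal C$ are equivalent:
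\begin{enumerate}
\item the volumes form a finite set;
\item the associated cones form a bounded family;
\item the multiplicities and the geometric genera are bounded;
\item the multiplicities and the volumes are bounded.
\end{enumerate}
\end{introthm}

The two substantial implications are the following theorems. The first one holds for any fixed index, without a Cohen--Macaulay assumption.

\begin{introthm}\label{bounded}
Let $n\geq 2$ and $r$ be positive integers and $v$ a positive real number. The associated cones of the $n$-dimensional singularities of general type with $rK_X$ Cartier and volume $v$ form a bounded family. In particular, these singularities have bounded multiplicity and embedding dimension.
\end{introthm}

\begin{introthm}\label{finite}
Let $n\geq 2$, $e$, and $V$ be positive integers. Only finitely many numbers in $(0,V]$ are volumes of $n$-dimensional Gorenstein singularities of general type of multiplicity at most $e$.
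\end{introthm}

Subsection~\ref{examples} shows that the numerical hypotheses are needed. The bounds that we obtain are not effective.

We record two consequences. Volumes of Gorenstein singularities do accumulate, already in dimension two. For complete intersections they do not.

\begin{introcor}\label{icis}
Let $n\geq 2$ and $V$ be positive integers. The $n$-dimensional isolated complete intersection singularities whose volume or geometric genus is at most $V$ have finitely many volumes. Those of positive volume have associated cones in a bounded family.
\end{introcor}

A quasi-homogeneous isolated singularity of general type is its own associated cone. Hence the finiteness of classical lists, such as the fourteen exceptional unimodal singularities, extends to every dimension, multiplicity, and genus.

\begin{introcor}\label{graded}
The quasi-homogeneous isolated Gorenstein singularities which are not log canonical, and have given dimension, multiplicity, and geometric genus, form a bounded family.
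\end{introcor}

To prove Theorem~\ref{bounded}, we bound the quotient of the cone and the Cartier index of its polarization. This reduction was used for klt cones in~\cite{Mor18}, where the index is bounded by hypothesis. Here the quotient is bounded by the theorem of Hacon, McKernan, and Xu~\cite{HMX18}, and the bound on the index has to be proved.

The proof of Theorem~\ref{finite} uses the limit method developed for log canonical thresholds in~\cite{dFM09,Kol08,dFEM10}. In those works the ambient variety is fixed, while our rings vary, and their limit is a formal singularity which need not be normal. We approximate the limit by algebraic singularities whose semi-log canonical modifications form a single family. Then we show that such a modification is determined by a finite jet of the ring.

\section{Preliminaries}

We work over $\cc$ and use the terminology of~\cite{KM98,Kol13}. A singularity is a closed point $x$ of an affine scheme $X$ of finite type and pure dimension $n\geq 2$. We shrink $X$ around $x$ freely and write $\mm$ for the ideal of $x$. The log discrepancy of a prime divisor $F$ over $X$ is denoted by $A_X(F)$, or by $A(F)$. If $X$ is reduced and Gorenstein but not normal, it is computed on the normalization with the conductor as boundary. The same notation is used for spectra of complete local rings.

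\subsection{Volumes and associated cones}

In this subsection, we recall log canonical modifications and the invariants that they define. The following theorem is due to Odaka and Xu~\cite{OX12}.

\begin{theorem}\label{OX}
Let $X$ be demi-normal. Let $\Delta$ be a $\qq$-divisor with coefficients in $[0,1]$ and no component in the singular locus, such that $K_X+\Delta$ is $\qq$-Cartier. There is a unique projective birational morphism $f\colon Y\to X$, an isomorphism over the points of codimension one, with the following property. If $E$ is the reduced exceptional divisor and $\Delta_Y=f^{-1}_*\Delta+E$, then $(Y,\Delta_Y)$ is slc and $K_Y+\Delta_Y$ is $f$-ample. If $X$ is normal, then so is $Y$.
\end{theorem}

\begin{notation}\label{not:D}
In the situation of Theorem~\ref{OX}, we write
\[
K_Y+\Delta_Y=f^*(K_X+\Delta)-D.
\]
The divisor $-D$ is exceptional and $f$-ample. By the negativity lemma $D$ is effective, and its support is $E$ and contains every contracted curve. The morphism $f$ is an isomorphism over the slc locus of $(X,\Delta)$.

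Now let $x\in X$ be of general type and $\Delta=0$. Then $E=f^{-1}(x)$ and $D=\sum a_iE_i$, where $a_i=-A_X(E_i)>0$. For rational $\lambda\geq 0$, we set
\[
\fa_\lambda=H^0(Y,\oo_Y(-\lceil\lambda D\rceil)),\qquad
\fa_{>\lambda}=H^0(Y,\oo_Y(-\lfloor\lambda D\rfloor-E)).
\]
\end{notation}

\begin{definition}
The \emph{associated cone} of $x\in X$ is $X_0=\Spec G$, where $G$ is the graded ring with pieces $G_\lambda=\fa_\lambda/\fa_{>\lambda}$. The \emph{volume} is
\begin{equation}\label{vol}
\Vol(X)=\lim_{\lambda\to\infty}\frac{n!\dim \oo_X/\fa_\lambda}{\lambda^n}=-(-D)^n=\sum_i a_iw_i,
\end{equation}
where $w_i=(K_Y+E)^{n-1}\cdot E_i$. If $X$ is Gorenstein, its \emph{geometric genus} is $p_g(X)=\dim\omega_X/h_*\omega_W$, where $h\colon W\to X$ is a resolution.
\end{definition}

For isolated singularities this is the volume of~\cite{BdFF12}, by~\cite[Theorem 3.2]{Zha14}. Since $-D$ is ample, the extended Rees algebra of the filtration is finitely generated. It gives a flat degeneration of $X$ to $X_0$.

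We will use the following results of Hacon, McKernan, and Xu, see~\cite[Theorem 1.3]{HMX14} and~\cite[Theorem 1.1]{HMX18}.

\begin{theorem}\label{HMX}
Consider the projective slc pairs $(Z,B)$ of dimension $n-1$ such that $K_Z+B$ is ample and the coefficients of $B$ belong to $\{1-\frac1q\mid q\in\zz_{>0}\}\cup\{1\}$.
\begin{enumerate}
\item The numbers $(K_Z+B)^{n-1}$ satisfy the descending chain condition. We denote their minimum by $\delta_n$.
\item The pairs with a given value of $(K_Z+B)^{n-1}$ form a bounded family. In particular, a fixed multiple of $K_Z+B$ is Cartier and very ample for all of them.
\end{enumerate}
\end{theorem}

By adjunction to the normalization of $E_i$, each $w_i$ is one of the numbers in (1).

\begin{lemma}\label{basic}
Let $x\in X$ be of general type and let $c$ be a positive integer.
\begin{enumerate}
\item If $c\geq\Vol(X)/\delta_n$, then $\mm^c\subset\fa_1$.
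\item If $\mm^c\subset \fa_1$, then $\Vol(X)\leq c^n\mult_xX$, and $A_X(F)\geq-c\ord_F(\mm)$ for every divisor $F$ over $X$.
\item If $X$ is Gorenstein, then $\Vol(X)\geq\delta_n$ and $p_g(X)=\dim\oo_X/\fa_{>1}$. In particular, $\mm^{p_g(X)}\subset\fa_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{vol} we have $a_i\delta_n\leq\Vol(X)$. This gives (1), and also the first claim of (3), since there $a_i\geq1$. In (2), the inclusions $\mm^{cj}\subset\fa_j$ bound the volume. Moreover,
\[
A_X(F)+\ord_F(D)=A_{Y,E}(F)\geq0,
\]
and $\dv_Y(h)\geq D$ for $h\in\mm^c$. This proves (2).

Assume that $X$ is Gorenstein. Then $p_g(X)$ is the colength of the ideal of those $h$ with $\ord_F(h)+A_X(F)>0$ for every $F$ lying over $x$. Taking $F=E_i$ shows that this ideal is contained in $\fa_{>1}$. Conversely, if $h\in\fa_{>1}$, then $\dv_Y(h)\geq\lambda D$ for some $\lambda>1$, so $\ord_F(h)+A_X(F)\geq(\lambda-1)\ord_F(D)>0$.
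\end{proof}

\subsection{Log discrepancies and parameters}

In this subsection, we compute log discrepancies by means of a finite projection. We deduce that a log canonical modification can be recognized from a finite jet.

\begin{notation}\label{not:J}
Let $R$ be a complete Gorenstein local $\cc$-algebra of dimension $n$ with residue field $\cc$, and let $z=(z_1,\dots,z_n)$ be a system of parameters. Then $R$ is free over $P=\cc[[z]]$. Its rank $\rho=\dim R/(z)$ is the multiplicity of the ideal $(z)$. We write $\ord$ for the order of a power series in $P$, and $\Nm$ and $\Tr$ for the norm and the trace of $R$ over $P$.

Choose a generator $\theta$ of the $R$-module ${\rm Hom}_P(R,P)$, and define $J\in R$ by $\Tr(h)=\theta(Jh)$. Up to a unit, $\Nm(J)$ is the discriminant of $R$ over $P$. Hence $R$ is reduced if and only if $\Nm(J)\neq0$.

Assume that $R$ is reduced. Then $dz_1\wedge\dots\wedge dz_n/J$ generates $\omega_R$. The exceptional prime divisors of the normalized blow-up of $(z)$ are called the \emph{Rees divisors} of $z$. They correspond to the extensions of $\ord$ to the components of $R$. For a Rees divisor $F$, the ramification formula gives
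\begin{equation}\label{hurwitz}
A(F)=n\ord_F(z)-\ord_F(J).
\end{equation}
For a singularity $x\in X$, we apply this notation to the completed local ring.
\end{notation}

\begin{lemma}\label{newton}
Assume that $R$ is reduced.
\begin{enumerate}
\item Every divisor $F$ lying over the closed point is a Rees divisor of some system of parameters.
\item Let $h\in R$ and write $\Nm(TJ-h)=\sum_{l=0}^{\rho}p_lT^{\rho-l}\in P[T]$. Then $A(F)+\ord_F(h)\geq0$ for all Rees divisors $F$ of $z$ if and only if $\ord(p_l)+nl\geq\ord(p_0)$ for all $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function field of $F$ has transcendence degree $n-1$. Choose $z_1,\dots,z_n\in\mm$ of the same finite order along $F$, such that $z_2/z_1,\dots,z_n/z_1$ are algebraically independent on $F$. By prime avoidance, we can add elements of a high power of $\mm$ to make them a system of parameters. Then $\ord_F$ restricts to a multiple of $\ord$ on $\cc[[z]]$, which proves (1).

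By~\eqref{hurwitz}, the first condition in (2) says that $z_1^nh/J$ is integral over the valuation ring of $\ord$. The characteristic polynomial of this element has coefficients $z_1^{nl}p_l/p_0$, so the second condition says the same.
\end{proof}

\begin{definition}
Let $x\in X$ be a reduced Gorenstein singularity, $g\in\oo_{X,x}$ a non-zero-divisor, $\beta\geq0$ a rational number, and $m$ a positive integer. A system of parameters $z$ is \emph{$m$-adapted} to $(X,\beta\dv g)$ if
\[
A_X(F)-\beta\ord_F(g)+\tfrac1m\ord_F(z)\geq0
\]
for every divisor $F$ over a neighborhood of $x$, with equality for the Rees divisors of $z$.
\end{definition}

\begin{lemma}\label{adapted-volume}
Let $x\in X$ be Gorenstein of general type, and let $z$ be $m$-adapted to $(X,\beta\dv g)$. Then $\Vol(X)\leq\rho/m^n$, with equality if $\beta=0$.
\end{lemma}

\begin{proof}
The inequalities for $F=E_i$ give $(z)\subset\fa_m$, so $\rho\geq m^n\Vol(X)$. Let $Y'$ be the normalized blow-up of $(z)$, and write $(z)\oo_{Y'}=\oo_{Y'}(-Z)$. If $\beta=0$, then $K_{Y'}+Z_{\rm red}$ equals the pull-back of $K_X$ minus $Z/m$, and it is log canonical. Hence $Y'=Y$ and $Z=mD$.
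\end{proof}

The next lemma is an instance of Newton approximation (cf.~\cite{Elk73}).

\begin{lemma}\label{hensel}
Let $O$ be a complete discrete valuation ring with uniformizer $\varpi$. Let $\Lambda$ and $\Lambda'$ be finite free commutative $O$-algebras, and assume that the discriminant of $\Lambda$ divides $\varpi^d$. Let $\alpha\colon\Lambda\to\Lambda'$ be an isomorphism of $O$-modules which is multiplicative modulo $\varpi^q$, where $q>2d$. Then $\alpha$ is congruent modulo $\varpi^{q-d}$ to an isomorphism of $O$-algebras.
\end{lemma}

\begin{proof}
The separability idempotent of $\Lambda[1/\varpi]$ is $\sum b_i\otimes b_i^*$, where $b_i$ is a basis of $\Lambda$ and $b_i^*$ is the dual basis for the trace form. Its product with $\varpi^d$ lies in $\Lambda\otimes_O\Lambda$. Hence $\varpi^d$ annihilates the Hochschild cohomology of $\Lambda$ over $O$ in positive degrees, with any coefficients.

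Write $\alpha(ab)-\alpha(a)\alpha(b)=\varpi^q\kappa(a,b)$. By associativity, $\kappa$ is a $2$-cocycle with values in the $\Lambda$-bimodule $\Lambda'/\varpi^q$. So there is an $O$-linear map $\gamma\colon\Lambda\to\Lambda'$ with
\[
\varpi^d\kappa(a,b)\equiv\alpha(a)\gamma(b)-\gamma(ab)+\gamma(a)\alpha(b)\pmod{\varpi^q}.
\]
Then $\alpha+\varpi^{q-d}\gamma$ is multiplicative modulo $\varpi^{2q-2d}$. Since $2q-2d>q$, we can iterate and pass to the limit.
\end{proof}

\begin{proposition}\label{determinacy}
Let $z$ be $m$-adapted to $(X,\beta\dv g)$, and let $q>2d$, where $d=\ord\Nm(Jg)$. Let $x'\in X'$ be an $n$-dimensional Gorenstein singularity with a system of parameters $z'$ and a function $g'$. Assume that there is an isomorphism of $\cc$-algebras
\[
\oo_{X,x}/(z)^q\simeq\oo_{X',x'}/(z')^q
\]
which sends $z$ to $z'$ and $g$ to $g'$. Then $z'$ is $m$-adapted to $(X',\beta\dv g')$.
\end{proposition}

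\begin{proof}
Let $u_j=z_j/z_1$ and let $O=\cc(u_2,\dots,u_n)[[z_1]]$ be the completed valuation ring of $\ord$. Set $\Lambda=R\otimes_PO$. The normalization of $\Lambda$ is the product of the completed valuation rings of the Rees divisors. Fix an even integer $N>0$ such that $N\beta$ and $N/m$ are integers, and set
\[
\psi=\frac{z_1^{Nn+N/m}}{g^{N\beta}J^N}\in\Lambda[1/z_1].
\]
We first show that adaptedness depends only on the $O$-algebra $\Lambda$ and on the class of $\psi$ modulo $1+z_1\Lambda$.

Let $f\colon Y\to X$ be the normalized blow-up of $(z)$, with $(z)\oo_Y=\oo_Y(-Z)$, and let $E=Z_{\rm red}$. Write
\[
K_Y+\Theta=f^*(K_X+\beta\dv g)-Z/m.
\]
The non-exceptional part of $\Theta$ is effective. Adaptedness means that the components of $E$ have coefficient one in $\Theta$, and that $(Y,\Theta)$ is log canonical near $E$. By~\eqref{hurwitz}, the first condition says that $\psi$ is a unit along every Rees divisor $F$. Suppose that it holds. By inversion of adjunction~\cite{Kaw07}, the second condition is then equivalent to the log canonicity of all pairs $(F^\nu,\Diff_{F^\nu}(\Theta-F))$.

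The variety $F^\nu$ is the normalization of $\pp^{n-1}$ in the corresponding residue field of the normalization of $\Lambda$. Changing $\theta$ multiplies $\psi|_F$ by a non-zero constant, so to compute the different we may assume that $J\in\oo_{X,x}$. On the chart where $z_j$ generates $(z)\oo_Y$, the sheaf $\oo_Y(N(K_Y+\Theta))$ is generated by
\[
u_j^{N/m}\,\psi\cdot\Big(\frac{dz_1}{z_1}\wedge du_2\wedge\dots\wedge du_n\Big)^{\otimes N}.
\]
Its residue along $F$ is a constant multiple of $u_j^{N/m}\psi|_F\,(du_2\wedge\dots\wedge du_n)^{\otimes N}$. The divisor of this residue on the chart is $-N\Diff_{F^\nu}(\Theta-F)$. This proves the claim.

Now lift the given isomorphism to an isomorphism $R\simeq R'$ of free $P$-modules. It is multiplicative modulo $(z)^q$, and it carries $\theta$ to a generator $\theta'$. With this choice, $J\equiv J'$ and $g\equiv g'$ modulo $(z)^q$. In particular $\ord\Nm(J'g')=d$, so $R'$ is reduced and $g'$ is a non-zero-divisor. By Lemma~\ref{hensel}, there is an isomorphism of $O$-algebras $\alpha\colon\Lambda\to\Lambda'$ with $\alpha(J)\equiv J'$ and $\alpha(g)\equiv g'$ modulo $z_1^{q-d}$. An element divides its norm, so $J'$ and $g'$ divide $z_1^d$ in $\Lambda'$. Hence $\alpha(J)/J'$ and $\alpha(g)/g'$ belong to $1+z_1\Lambda'$, and so does $\alpha(\psi)/\psi'$.
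\end{proof}

\subsection{Bounded families of cones}

In this subsection, we fix the meaning of boundedness and reduce it to numerical conditions.

\begin{definition}
A class of finitely generated $\qq_{\geq0}$-graded algebras with $G_0=\cc$ is \emph{bounded} if its members are fibers of a flat, finitely generated, $\qq_{\geq 0}$-graded algebra over a scheme of finite type. In this case, we also say that their spectra form a bounded family.
\end{definition}

\begin{lemma}\label{hilb}
A class of associated cones is bounded if and only if the algebras $G$ are generated in bounded degrees and have finitely many Hilbert functions. In this case, the singularities have finitely many volumes, and their multiplicities and embedding dimensions are bounded.
\end{lemma}

\begin{proof}
The conditions are necessary by flatness. If they hold, then the algebras are quotients of finitely many positively graded polynomial rings. So they are parametrized by finitely many multigraded Hilbert schemes, which are projective~\cite{HS04}.

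The Hilbert function determines the volume by~\eqref{vol}. Suppose that $G$ is generated in degrees at most $N$, and lift homogeneous generators to $\mm$. The filtration $\fa_\lambda$ is cofinal with the $\mm$-adic one, so in the local ring $\fa_\lambda$ is generated by the monomials of weight at least $\lambda$ in these lifts. Thus the lifts generate $\mm$, and $\fa_{Nj}\subset\mm^j$ for all $j$. The latter gives $\mult_xX\leq N^n\Vol(X)$.
\end{proof}

\subsection{Examples}\label{examples}

In this subsection, we test the hypotheses of the main theorems on surfaces.

\begin{example}
The hypersurfaces $x^2+y^3+y^2z^3+z^{9+p}=0$ with $p\geq1$ have Milnor number $16+p$, so they do not form a bounded family. Their log canonical modification is the blow-up with weights $(9,6,2)$. All of them have volume $\frac16$ and associated cone $x^2+y^3+y^2z^3=0$. Thus the degeneration is necessary, and the cone need not be normal.
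\end{example}

\begin{example}
For $p\geq4$, the triangle singularity of type $(p,p,p)$ is Gorenstein, with geometric genus one, volume $1-\frac3p$, and multiplicity $3p-9$ (see~\cite{Lau77}). So the bound on the multiplicity cannot be omitted from Theorems~\ref{main} and~\ref{finite}, and an upper bound on the volume does not suffice in Theorem~\ref{bounded}. On the other hand, the double points $x^2+y^3+z^p=0$ with $p\geq7$ have unbounded volumes $(p-6)^2/6p$.
\end{example}

\begin{example}
Let $C$ be a curve of genus $g\geq3$. The cone over $C$ polarized by $(2g-2)K_C$ has volume one and multiplicity $(2g-2)^2$. So Theorem~\ref{bounded} needs the bound on the index. The simple elliptic singularities show that its last assertion fails for volume zero.
\end{example}

\begin{example}
Consider the star-shaped graph of rational curves with a central $(-3)$-curve and three arms: a $(-3)$-curve, a $(-4)$-curve, and a chain of $q-1$ curves of self-intersection $-2$. It is the graph of a rational singularity of multiplicity six. For $q\geq3$ the volume is $(\frac5{12}-\frac1q)^2/(\frac{17}{12}+\frac1q)$, which increases to $\frac{25}{204}$. So Theorem~\ref{finite} fails for $\qq$-Gorenstein singularities.
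\end{example}

\section{Proof of boundedness}

\begin{proof}[Proof of Theorem~\ref{bounded}]
We use Notation~\ref{not:D} and assume that $rK_X\sim0$. All the bounds below depend only on $n$, $r$, and $v$.

\medskip
\textbf{Step 1:} We show that the numbers $a_i$ and $w_i$ take finitely many values.
Each $a_i$ is a positive multiple of $\frac1r$, and $\sum a_iw_i=v$. Hence $a_i\leq v/\delta_n$, and $E$ has at most $rv/\delta_n$ components. Fix the number of components and the $a_i$. By Theorem~\ref{HMX}(1), any sequence of possible vectors $(w_i)$ has a subsequence which is non-decreasing in each entry. This subsequence is constant, because $\sum a_iw_i$ is fixed. So there are finitely many such vectors.

\medskip
\textbf{Step 2:} We bound the exceptional divisor.
For a small rational $\eta>0$, the pair $(Y,E-\eta D)$ is klt. Indeed, $(Y,E)$ is log canonical, $D$ is $\qq$-Cartier with support $E$, and $Y\setminus E$ is klt. We use the following result of Koll\'ar~\cite[Theorem 2]{Kol11}: if $(Y,\Gamma)$ is dlt and $M$ is an integral divisor with $M\sim_\qq\Gamma'$ for some $0\leq\Gamma'\leq\Gamma$, then $\oo_Y(-M)$ is Cohen--Macaulay. Locally on $Y$, we have $E\sim_\qq E-\eta D$. Hence
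\begin{equation}\label{CM}
\oo_Y(L)\text{ and }\oo_Y(L-E)\text{ are Cohen--Macaulay}
\end{equation}
for every integral $\qq$-Cartier divisor $L$. Taking $L=0$, we see that $E$ is Cohen--Macaulay.

Let $B=\Diff_E(0)$. By the classification of log canonical surface pairs with reduced boundary (see~\cite[Theorem 4.15]{KM98} and~\cite[\S3.3]{Kol13}), at a codimension one point of $E$ one of the following holds:
\begin{itemize}
\item $E$ has a node, $B=0$, and $K_Y+E$ is Cartier;
\item $E$ is smooth, $B$ has coefficient $1-\frac1q$, and $q(K_Y+E)$ is Cartier;
\item $E$ is smooth, $B$ has coefficient $1$, and $2(K_Y+E)$ is Cartier.
\end{itemize}
Thus $E$ is demi-normal. By adjunction $(E,B)$ is slc, and $K_E+B$ is ample of volume $\sum w_i$. By Step 1 and Theorem~\ref{HMX}(2), there is a bounded integer $m$, divisible by $2r$, such that $H=m(K_E+B)$ is a very ample Cartier divisor.

\medskip
\textbf{Step 3:} We prove that $mD$ is Cartier.
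Let $L=m(K_Y+E)\sim-mD$, and consider the exact sequence
\[
0\to\oo_Y(L-E)\to\oo_Y(L)\to\mathcal Q\to0.
\]
By~\eqref{CM}, the sheaf $\mathcal Q$ is a maximal Cohen--Macaulay $\oo_E$-module. Since $m$ is even and $mB$ is integral, the list in Step 2 shows that $L$ is Cartier at all points of codimension at most one of $E$. So $\mathcal Q$ and $\oo_E(H)$ agree outside a subset of codimension two of $E$. Both sheaves are $S_2$, so they are isomorphic.

Given $y\in E$, choose a local section of $\oo_Y(L)$ which generates $\mathcal Q$ at $y$. Near $y$, its divisor of zeros meets $E$ in codimension at least two in $E$. This divisor is effective and $\qq$-Cartier, so it does not contain $y$. Hence $L$ is Cartier at $y$. We conclude that $mD$ is Cartier and $\oo_Y(-mD)|_E\simeq\oo_E(H)$.

\medskip
\textbf{Step 4:} We bound the degrees of the generators of $G$.
Let $\lambda>1$ be rational. For $\eta>0$ small, the divisor $\Gamma=E-\eta D-(\lceil\lambda D\rceil-\lambda D)$ satisfies $0\leq\Gamma\leq E-\eta D$, and
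\[
-\lceil\lambda D\rceil\sim_\qq K_Y+\Gamma+(\lambda-1-\eta)(-D).
\]
On a small $\qq$-factorialization of $Y$, which exists by~\cite{BCHM10}, the transform of $\Gamma$ is a klt boundary. We apply Kawamata--Viehweg vanishing there, over $X$ and over $Y$. By the Leray spectral sequence,
\begin{equation}\label{vanishing}
H^j(Y,\oo_Y(-\lceil\lambda D\rceil))=0\qquad\text{for }j>0\text{ and }\lambda>1.
\end{equation}
Consider the $\oo_E$-modules
\[
\mathcal G_\lambda=\oo_Y(-\lceil\lambda D\rceil)/\oo_Y(-\lfloor\lambda D\rfloor-E).
\]
Note that $\lfloor\lambda D\rfloor+E=\lceil\lambda'D\rceil$ for $\lambda'$ slightly larger than $\lambda$. So~\eqref{vanishing} shows that, for $\lambda>1$, the sheaf $\mathcal G_\lambda$ has no higher cohomology and $H^0(\mathcal G_\lambda)=G_\lambda$. By Step 3, we have $\mathcal G_{\lambda+m}=\mathcal G_\lambda(H)$ and $G_m=H^0(E,\oo_E(H))$. Hence $\mathcal G_\lambda$ is $0$-regular with respect to $H$ for $\lambda>(n-1)m+1$. By Castelnuovo--Mumford regularity, $G_m\otimes G_\lambda\to G_{\lambda+m}$ is surjective in this range. Thus $G$ is generated in degrees at most $nm+1$.

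\medskip
\textbf{Step 5:} We show that there are finitely many Hilbert functions.
If $G_\lambda\neq0$, then some $\lambda a_i$ is an integer. By Step 1, the degrees which occur have a bounded common denominator. For $\lambda\in(1,m+1]$ and $j\geq0$, the number $\dim G_{\lambda+jm}=\chi(\mathcal G_\lambda(jH))$ is a polynomial in $j$ of degree less than $n$. So it suffices to bound $\dim G_\lambda$ for each fixed $\lambda>0$.

Let $G^i$ be the image of $G$ in the graded ring of the valuation $\ord_{E_i}/a_i$. It is a domain, and $G$ embeds in $\prod_iG^i$. Choose positive integers $k$ and $j$ with $k\lambda=jm$. If $G^i_\lambda\neq0$, then multiplication by the $(k-1)$-st power of a non-zero element embeds it in
\[
G^i_{jm}\subset H^0(E_i,\oo_{E_i}(jH)).
\]
Since $jH$ is very ample, the last space has dimension at most $(jm)^{n-1}w_i+n-1$. The theorem now follows from Lemma~\ref{hilb}.
\end{proof}

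\section{Proof of finiteness}

\begin{proof}[Proof of Theorem~\ref{finite}]
Suppose that $x_i\in X_i$ is a sequence of singularities as in the statement, with pairwise different volumes in $(0,V]$. We may assume that all of them have multiplicity exactly $e$. By Lemma~\ref{basic}, there is a positive integer $c$ such that
\begin{equation}\label{lower}
A_{X_i}(F)\geq-c\ord_F(\mm)
\end{equation}
for every $i$ and every divisor $F$ over $X_i$.

\medskip
\textbf{Step 1:} We construct a limit of the sequence.
Choose a minimal reduction $t=(t_1,\dots,t_n)$ of the maximal ideal of each $\oo_{X_i,x_i}$, and write $\ft$ for the ideal that it generates. The completion $R_i$ is a free $\cc[[t]]$-algebra of rank $e$. Choose a basis starting with $1$. Fix a non-principal ultrafilter on the set of indices. The corresponding ultrapower $K$ of $\cc$ is isomorphic to $\cc$ as a field, so the previous results apply over $K$.

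Taking the ultraproduct of each coefficient of the structure constants, we obtain a free $K[[t]]$-algebra $R$ of rank $e$. For every $N$, the ring $R/\ft^N$ is the ultraproduct of the rings $R_i/\ft^N$. In particular, $R/\ft$ is local with residue field $K$ and one-dimensional socle. So $R$ is a complete Gorenstein local ring of dimension $n$.

Let $z$ be a system of parameters of $R$, let $h\in R$, and let $q\geq1$. Choose $N$ with $\ft^N\subset(z)^q$, and represent $z$ and $h$ modulo $\ft^{N+1}$ by elements $z^{(i)}$ and $h^{(i)}$ of $\oo_{X_i,x_i}$. By Nakayama's lemma, $\ft^N\subset(z^{(i)})^q$ for almost all $i$. Hence $z^{(i)}$ is a system of parameters, and $R/(z)^q$ is the ultraproduct of the rings $R_i/(z^{(i)})^q$. The elements $\theta$, $J$, and $p_l$ of Notation~\ref{not:J} and Lemma~\ref{newton} are computed modulo $(z)^q$ by linear algebra in this finite-dimensional ring. So, for suitable generators $\theta^{(i)}$,
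\begin{equation}\label{transfer}
\min\{q,\ord p_l\}=\min\{q,\ord p_l^{(i)}\}\quad\text{for all $l$ and almost all $i$.}
\end{equation}

\medskip
\textbf{Step 2:} We prove that $R$ is reduced, and log canonical away from its closed point.
Apply Lemma~\ref{newton}(2) to $R_i$ with $z=t$, $h=t_1^c$, and $l=e$. By~\eqref{lower}, we get $\ord\Nm(J^{(i)})\leq(n+c)e$. By~\eqref{transfer}, we have $\Nm(J)\neq0$, so $R$ is reduced.

Now let $z$ be any system of parameters of $R$, let $h=t_j^c$, and take $q>\ord p_0$. The inequalities of Lemma~\ref{newton}(2) hold for $R_i$ by~\eqref{lower}. By~\eqref{transfer} they hold for $R$. Using Lemma~\ref{newton}(1), we conclude that
\begin{equation}\label{lowerR}
A(F)\geq-c\ord_F(\ft)
\end{equation}
for every divisor $F$ lying over the closed point of $\Spec R$.

Let $J_t$ be the element $J$ for the parameters $t$, and set $\varphi=t_1\Nm(J_t)\in K[[t]]$. The ring $R[1/\varphi]$ is \'etale over $K[[t]]$. By~\cite{Hir64}, there is a projective resolution $W\to\Spec R$, an isomorphism over $\{\varphi\neq0\}$, such that $\ft\oo_W$ is invertible and $\varphi$ vanishes exactly on a simple normal crossing divisor $\Sigma=\sum\Sigma_j$. The morphism $W\to\Spec K[[t]]$ is \'etale outside $\Sigma$. If $\mathcal J$ denotes its Jacobian ideal, which is locally principal, then
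\begin{equation}\label{jac}
A(\Sigma_j)=1+\ord_{\Sigma_j}(\mathcal J)-\ord_{\Sigma_j}(J_t).
\end{equation}

Suppose that $\Sigma_j$ does not lie over the closed point. It meets some component $\Sigma_k$ which does. The monomial valuation with weights $(N,1)$ along $\Sigma_j\cap\Sigma_k$ has log discrepancy $NA(\Sigma_j)+A(\Sigma_k)$, and its value on $\ft$ does not depend on $N$. By~\eqref{lowerR}, it follows that $A(\Sigma_j)\geq0$.

\medskip
\textbf{Step 3:} We do not know yet that $R$ fails to be log canonical at its closed point, so we add a boundary if necessary.
Let $\tau$ be the minimum of $A(\Sigma_j)/\ord_{\Sigma_j}(\ft)$ over the components lying over the closed point. The Rees divisors of $t$ appear on $W$, so $\tau\leq n$ by~\eqref{hurwitz}.

If $\tau<0$, set $g=1$, $\beta=0$, and $\epsilon=-\tau$.

If $\tau\geq0$, choose a rational $\epsilon\in(0,1)$ with $\epsilon^ne<\delta_n$. Set $\beta=(\tau+\epsilon)/(n+1)<1$, and let $g$ be a product of $n+1$ general $K$-linear forms in $t$. By Bertini's theorem, applied to the strata of $\Sigma$ in the closed fiber, $\Sigma$ and the moving parts of the divisors of these forms have simple normal crossings. We add these moving parts to $\Sigma$ and replace $\varphi$ by $g\varphi$. The new components have log discrepancy one, and $g$ has order one along them. On the old ones, $g$ has order $(n+1)\ord_{\Sigma_j}(\ft)$.

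In both cases, we have
\begin{equation}\label{eps}
A(\Sigma_j)-\beta\ord_{\Sigma_j}(g)\geq-\epsilon\ord_{\Sigma_j}(\ft)\quad\text{for all }j,
\end{equation}
and the left-hand side is negative for some $j$.

\medskip
\textbf{Step 4:} We realize $R$ as a formal slice of an algebraic singularity.
Embed $W$ in $\pp^M_{K[[t]]}$. Since $W$ is regular, it is locally defined by $M$ equations. By Popescu's theorem~\cite{Pop86}, the ring $K[[t]]$ is a filtered colimit of smooth $K[t]$-algebras. Our data are of finite presentation. So there are a smooth $K[t]$-algebra $S$, a homomorphism of $K[t]$-algebras $\sigma\colon S\to K[[t]]$, and the following objects over $T=\Spec S$, which pull back to the given ones:
\begin{itemize}
\item a finite free $S$-algebra $R_S$, with a generator of the $R_S$-module ${\rm Hom}_S(R_S,S)$, and hence elements $J_t\in R_S$ and $\varphi\in S$;
\item a closed subscheme $\mathcal W\subset\pp^M_T$, locally defined by $M$ equations, with a $T$-morphism to $\mathcal X=\Spec R_S$ which is an isomorphism over $\{\varphi\neq0\}$;
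\item locally principal closed subschemes $\mathcal S_j\subset\mathcal W$, which pull back to the $\Sigma_j$.
\end{itemize}
On $W$, each of the ideals $(\varphi)$, $\ft$, $(g)$, $(J_t)$, and $\mathcal J$ is a product of powers of the ideals of the $\Sigma_j$. Enlarging $S$, we may assume that the same identities hold on $\mathcal W$.

Let $s\in T$ be the image of the closed point, and let $o\in\mathcal X$ be the unique point over $s$. We shrink $T$ around $s$ freely. Complete $t$ to a regular system of parameters $t,y_1,\dots,y_b$ at $s$. Given $N\geq2$, we can subtract polynomials in $t$ from the $y_k$ so that
\begin{equation}\label{slice}
\sigma(y_k)\in\ft^N\quad\text{for all }k.
\end{equation}
Let $w\in\mathcal W$ be a closed point over $s$. By~\eqref{slice}, the cotangent space of $\pp^M_{K[[t]]}$ at $w$ is the quotient of that of $\pp^M_T$ by the span of the $dy_k$. The $M$ equations of $\mathcal W$, together with the equations of the $\mathcal S_j$ through $w$, are linearly independent in this quotient, because $(W,\Sigma)$ has simple normal crossings. Hence, after shrinking $T$,
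\begin{equation}\label{logsmooth}
\textstyle(\mathcal W,\sum\mathcal S_j)\text{ is log smooth over }\mathbb A^b\text{ via }y,\text{ of relative dimension }n.
\end{equation}

In particular $\{\varphi=0\}$ is nowhere dense in $\mathcal W$, so $\mathcal W\to\mathcal X$ is a log resolution. The scheme $\mathcal X$ is Gorenstein and generically \'etale over $T$, hence reduced. Formula~\eqref{jac} also holds on $\mathcal W$, so the components of $\mathcal S_j$ have log discrepancy $A(\Sigma_j)$. Therefore~\eqref{eps} gives
\begin{equation}\label{epsX}
A_{\mathcal X}(F)-\beta\ord_F(g)\geq-\epsilon\ord_F(\ft)
\end{equation}
for every divisor $F$ over $\mathcal X$.

The locus $V(\ft)$ has codimension $n\geq2$, so the conductor on the normalization of $\mathcal X$ is reduced. A one-dimensional reduced Gorenstein local ring with reduced conductor is regular or a node. Hence $\mathcal X$ is demi-normal. The components of $\dv g$ are reduced and have log discrepancy one, so they do not lie in the singular locus. Thus $(\mathcal X,\beta\dv g)$ is slc outside $V(\ft)$, and by Step 3 it is not slc at $o$.

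\medskip
\textbf{Step 5:} We find one system of parameters which is adapted on all algebraic slices.
Let $f\colon(\mathcal Y,\Delta_{\mathcal Y})\to\mathcal X$ be the modification of $(\mathcal X,\beta\dv g)$ given by Theorem~\ref{OX}, with $\mathcal E$ and $\mathcal D$ as in Notation~\ref{not:D}. It does not depend on $y$. The fiber $f^{-1}(o)$ is connected, because $\mathcal X$ is $S_2$. It meets $\mathcal E$, because the pair is not slc at $o$. Hence it is contained in $\mathcal E$.

Fix any $y$ satisfying~\eqref{slice}, and let $\pi\colon\mathcal Y\to\mathbb A^b$ be the induced morphism. Let $\Gamma$ be the boundary on $\mathcal W$ formed by the exceptional divisors and the transforms of the conductor and of $\beta\dv g$. Since $K_{\mathcal Y}+\Delta_{\mathcal Y}$ is slc and $f$-ample, the negativity lemma gives
\[
A_{\mathcal Y,\Delta_{\mathcal Y}}(F)\geq A_{\mathcal W,\Gamma}(F)
\]
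for all $F$. Together with~\eqref{logsmooth}, this shows that $(\mathcal Y,\Delta_{\mathcal Y}+\pi^*H)$ is slc for every simple normal crossing divisor $H$ on an open subset of $\mathbb A^b$.

By~\cite[Corollary 4.55]{Kol23}, this condition says that $(\mathcal Y,\Delta_{\mathcal Y})\to\mathbb A^b$ is locally stable. That is, $\pi$ is flat, the support of $\Delta_{\mathcal Y}$ contains no component of a fiber, $\pi$ is smooth at the generic points of the intersection of this support with a fiber, and the fibers of the pair are slc.

Let $X'\subset\mathcal X$ and $Y'\subset\mathcal Y$ be the fibers over $0\in\mathbb A^b$. Near $o$, we have $X'\cap V(\ft)=\{o\}$. So $f^{-1}(o)=\mathcal E\cap Y'$ has pure dimension $n-1$, and $Y'\to X'$ is birational. In particular, $o\in X'$ is a reduced Gorenstein singularity.

Choose $m$ such that $m\epsilon$ is an integer and $-m\mathcal D$ is Cartier and globally generated. Since $\dim f^{-1}(o)=n-1$, there are sections $z_1,\dots,z_n\in R_S$ of the ideal $\oo_{\mathcal Y}(-m\mathcal D)$ which generate it along $f^{-1}(o)$. Neither $m$ nor $z$ depends on $y$.

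The ideal $(z)\oo_{Y'}$ is invertible and relatively ample near $f^{-1}(o)$. So $z$ is a system of parameters of $X'$, and the normalization of $Y'$ is the normalized blow-up of $(z)$. We have
\[
K_{Y'}+\Delta_{\mathcal Y}|_{Y'}=f^*(K_{X'}+\beta\dv g)-\mathcal D|_{Y'}.
\]
The pair on the left is slc. Each component of $f^{-1}(o)$ has coefficient one in it, because it lies in $\mathcal E$ and $\mathcal Y$ is smooth at its generic point. This says exactly that $z$ is $m$-adapted to $(X',\beta\dv g)$.

By~\eqref{epsX}, the coefficient of $\mathcal D$ along a component $F$ of $\mathcal E$ is at most $\epsilon\ord_F(\ft)$. So $\ft^{m\epsilon}$ is integral over $(z)$ in $\oo_{\mathcal X,o}$, and hence in $R$. It follows that $\ft^{N_0}\subset(z)$ in $\oo_{\mathcal X,o}$ for some $N_0$, that $z$ is a system of parameters of $R$, and that
\begin{equation}\label{rho}
\rho:=\dim_KR/(z)\leq(m\epsilon)^ne.
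\end{equation}

\medskip
\textbf{Step 6:} We return to the sequence $X_i$.
Let $d=\ord\Nm(Jg)$, computed in $R$ with respect to $z$, and let $q=2d+2$. Choose $y$ satisfying~\eqref{slice} with $N=N_0q$. Then $\sigma$ induces an isomorphism $\oo_{X',o}/\ft^N\simeq R/\ft^N$, and so an isomorphism
\begin{equation}\label{jets}
\oo_{X',o}/(z)^q\simeq R/(z)^q
\end{equation}
which respects $z$ and $g$.

There is a finitely generated $\cc$-subalgebra $C\subset K$ over which the following are defined: the singularity $o\in X'$, the functions $z$ and $g$, a log resolution of them, and the multiplication table of the algebra~\eqref{jets} in some basis. After localizing $C$, on every closed fiber over $\Spec C$ we get a reduced Gorenstein singularity on which $z$ is $m$-adapted, with the same value of $d$. Its algebra $\oo/(z)^q$ is given by the specialized multiplication table.

The inclusion $C\subset K$ is the ultraproduct of homomorphisms $C\to\cc$, defined for almost all $i$. Let $o_i\in X_i'$ be the corresponding fibers. By Step 1 and~\eqref{jets}, for almost all $i$ there is an isomorphism
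\[
\oo_{X'_i,o_i}/(z)^q\simeq\oo_{X_i,x_i}/(z^{(i)})^q
\]
which sends $z$ to $z^{(i)}$ and $g$ to $g^{(i)}$. By Proposition~\ref{determinacy}, the system $z^{(i)}$ is $m$-adapted to $(X_i,\beta\dv g^{(i)})$. Its colength is $\rho$.

If $\tau\geq0$, then Lemma~\ref{adapted-volume} and~\eqref{rho} give $\Vol(X_i)\leq\epsilon^ne<\delta_n$, contradicting Lemma~\ref{basic}(3). So $\tau<0$ and $\beta=0$. Now Lemma~\ref{adapted-volume} gives $\Vol(X_i)=\rho/m^n$ for almost all $i$. This contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{bounded} shows that (1) implies (2). Assume (2). The multiplicities are bounded by Lemma~\ref{hilb}, and $p_g(X)=\sum_{\lambda\leq1}\dim G_\lambda$ by Lemma~\ref{basic}(3). So (3) holds. Lemma~\ref{basic} also gives $\Vol(X)\leq p_g(X)^n\mult_xX$, so (3) implies (4). Finally, (4) implies (1) by Theorem~\ref{finite}.
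\end{proof}

\begin{proof}[Proof of Corollary~\ref{icis}]
Log canonical singularities have volume zero, so we may assume that $X$ is of general type. By Theorem~\ref{main}, it suffices to bound the multiplicity. By Lemma~\ref{basic}, we have $A_X(F)\geq-c\ord_F(\mm)$ for a bounded integer $c$. Let $z$ be a minimal reduction of $\mm$. By~\eqref{hurwitz}, we have $\ord_F(J)\leq(n+c)\ord_F(\mm)$ for each Rees divisor $F$ of $z$. Hence $\theta(h)=\Tr(h/J)$ has positive order for every $h\in\mm^{n+c+1}$. Since $\theta$ induces a perfect pairing on $R/(z)$, we get $\mm^{n+c+1}\subset(z)$.

Let $s$ be the embedding dimension of the Artinian complete intersection $R/(z)$. Its socle is generated by the determinant of an $s\times s$ matrix with entries in $\mm$. Thus $s\leq n+c$, and
\[
\mult_xX=\dim R/(z)\leq\binom{2(n+c)}{n+c}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{graded}]
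Let $f\colon Y\to X$ be the weighted blow-up defined by the grading. Its exceptional divisor $E$ is prime and $-E$ is $f$-ample. Locally $(Y,E)$ is a finite quotient of a log smooth pair, so it is log canonical. Since $X$ is not log canonical, we have $A_X(E)<0$. Hence $f$ is the log canonical modification, and the ideals $\fa_\lambda$ form the filtration by degree, up to scaling. So $X_0\simeq X$, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
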